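# The mass of asymptotically locally hyperbolic manifolds is bounded below

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mass of a complete asymptotically locally hyperbolic spin $n$-manifold with $R\ge -n(n-1)$ is bounded below by a constant depending only on the data at infinity. The conformal infinity, the interior topology and the spin structure are arbitrary. In dimension three no topological hypothesis remains, which settles the open case of higher genus infinity. The same method shows that static vacuum solutions near hyperbolic space are global minimizers of mass. It also gives the asymptotic expansion of Gromov's total mean curvature invariant of fill-ins, up to an error of optimal order.

## 1. Introduction

Liu, Shi and Zhu [LSZ] studied two linked questions. What survives of the positive mass theorem for a general structure at infinity? How large can the total mean curvature of a fill-in be? For ALF and ALG ends they proved positivity under an incompressibility hypothesis. Without a topological hypothesis, the ALF mass can be arbitrarily negative [BrH].

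With a negative cosmological constant the mass can again be negative, but it is expected to be bounded below [HM]. Chruściel, Delay and Wutte conjectured a lower bound depending only on the conformal infinity [CDW, §6 and Table 1]. We prove such a bound and apply it to fill-ins.

### Setting

Let $n\ge3$ and write $\hat R=R+n(n-1)$. Mean curvature is taken with respect to the outward normal, so that it is positive for Euclidean balls. For a metric $b$ and a function $V>0$ put
$$\mathcal S=V\,\mathrm{Ric}_b-\nabla^2V+(\Delta V)\,b .$$
The pair $(b,V)$ is *static vacuum* if $\hat R_b=0$ and $\mathcal S=0$.

Let $(\Sigma^{n-1},\gamma)$ be a closed Riemannian manifold and $N>0$ a smooth function on it. A *reference* for $(\gamma,N)$ is a smooth pair
$$b=z^{-2}(dz^2+\gamma_z),\qquad V=N_z/z\qquad\text{on }(0,z_1]\times\Sigma$$
such that $(\gamma_z,N_z)$ is $C^3$ up to $z=0$, equals $(\gamma,N)+O(z^2)$, and satisfies
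$$|\hat R_b|+V^{-1}|\mathcal S|_b\le Kz^{n+1/2}.\tag{1}$$

References always exist. Truncate the Fefferman–Graham expansion [FG, Ch. 3–4] of $N^2dt^2+\gamma$ at order $z^n$, setting the trace-free part of the $z^n$ coefficient to zero. This gives a metric $g_+=V^2dt^2+b$ with $|\mathrm{Ric}+ng_+|=O(z^{n+1/2})$, which implies (1). Writing $\mathfrak d=(\gamma,N)$, it has the form
$$(\gamma_z,N_z)=T_z(\mathfrak d):=\mathfrak d+\sum_{2\le 2j\le n}z^{2j}\mathfrak d_{2j}+z^n\log z\;\mathfrak d' .\tag{2}$$
The coefficients are natural differential expressions in $\mathfrak d$, and $\mathfrak d'=0$ for odd $n$. The usual Kottler backgrounds $b=dr^2/(r^2+k)+r^2\gamma$, $V=\sqrt{r^2+k}$, with $\mathrm{Ric}_\gamma=(n-2)k\gamma$, are also references.

A manifold $(M,g)$ has an *end asymptotic to $b$* if it has an end $(0,z_2]\times\Sigma$, for some $z_2>0$, on which $e=g-b$ satisfies $|e|_b+|\nabla e|_b=O(z^\tau)$ with $\tau>n/2$. Its mass is the Chruściel–Herzlich integral [CH]
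$$m(g)=\liminf_{z\to0}\int_{\{z\}\times\Sigma}\mathbb U(\nu)\,dA_b,\qquad \mathbb U=V(\operatorname{div}e-d\operatorname{tr}e)+(\operatorname{tr}e)\,dV-e(\nabla V,\cdot),$$
where $\nu$ is the unit normal pointing to infinity. This is a finite limit when $V\hat R_g$ is integrable on the end.

### Results

**Theorem A.** *For every reference $(b,V)$ there is a constant $C$ such that*
$$m(g)\ge -C$$
*for every complete spin manifold $(M^n,g)$ with $R_g\ge-n(n-1)$ and an end asymptotic to $b$. The manifold may have arbitrary further ends, and a compact boundary with $H\ge0$, for instance a minimal one. For $n=3$ the spin hypothesis can be dropped.*

With the reference (2), the constant depends only on $(\Sigma,\gamma,N)$.

Near hyperbolic space we find the sharp bound. Let $b_0$ be the metric of $\mathbb H^n$ and let $V_0$ be the hyperbolic cosine of the distance to a point. Then $V_0^{-2}b_0$ is a round hemisphere. Here we define ends and mass using $z=1/V_0$.

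**Theorem B.** *There is $\epsilon_n>0$ with the following property. Let $(b,V)$ be a smooth static vacuum pair on the open hemisphere such that $(V_0^{-2}b,\,V/V_0)$ is $\epsilon_n$-close to $(V_0^{-2}b_0,1)$ in $C^2$ of the closed hemisphere. Let $(M,g)$ be a complete connected spin manifold without boundary, with $R_g\ge-n(n-1)$ and an end asymptotic to $b$. Then $m(g)\ge0$, and $m(g)=0$ only if $g$ is isometric to $b$.*

These static solutions form an infinite-dimensional family, with arbitrary boundary data near the round data [ACD, Lee].

For fill-ins, suppose that $\Sigma$ bounds a compact spin manifold. Let $\Lambda_\lambda(\Sigma,\gamma)$ be the supremum of $\int_\Sigma H$ over compact spin manifolds with boundary $(\Sigma,\gamma)$, $H>0$ and $R\ge-n(n-1)\lambda^2$.

**Theorem C.** *There are local invariants $a_j,a'$ of $\gamma$, with $a_1=\frac{R_\gamma}{2(n-2)}$ and with $a'=0$ for odd $n$, such that as $\lambda\to\infty$*
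$$\Lambda_\lambda=(n-1)|\Sigma|\,\lambda+\sum_{2\le2j<n}\lambda^{1-2j}\int_\Sigma a_j+\lambda^{1-n}\log\lambda\int_\Sigma a'+O(\lambda^{1-n}).$$
*In particular, $\Lambda_\lambda=2|\Sigma|\lambda+2\pi\chi(\Sigma)\lambda^{-1}+O(\lambda^{-2})$ for every closed orientable surface.*

The order of the error is optimal. On a square flat torus the local terms vanish, while large regions of the Horowitz–Myers metric give $\int H\ge(n-1)|\Sigma|\lambda+c\lambda^{1-n}$ with $c>0$.

### Previous results

To my knowledge, lower bounds for this mass were known only for special conformal infinities.

* **Round spheres.** Positivity for spin manifolds is due to Wang [Wa] and Chruściel–Herzlich [CH]. Their method applies when there are Killing spinors at infinity. See [HKLZ, Ts] for non-spin manifolds in all dimensions.
* **Flat tori.** Brendle and Hung [BH] proved the sharp Horowitz–Myers bound for $n\le7$.
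* **Higher genus, $n=3$.** Lee and Neves [LN] proved a sharp bound, assuming a nonpositive mass aspect and a horizon of the same genus as infinity. The general case, with or without horizon, is listed as open in [CDW].
* **Weighted energy, $n=3$.** Chruściel and Wutte [CW] proved positivity of a suitably weighted energy, for general initial data, when infinity is a sphere or a torus with compatible spin structure.

Finiteness of $\Lambda_\lambda$ was conjectured by Gromov. After special cases in [SWW, LSZ], it was proved by Bär [B1] and Frenck–Hanke–Hirsch [FHH]; for non-spin fill-ins see [FHH, WW]. Some lower bound on $H$ is necessary [B2, Wz]. The best general estimate for large $\lambda$ was Bär's $\Lambda_\lambda\le(n-1)|\Sigma|\lambda+O(1)$.

Our theorems are Riemannian. They cover maximal initial data with the dominant energy condition, but not general initial data. We do not determine the best constant in Theorem A.

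### Method

Without Killing spinors at infinity, Witten's boundary term [Wi] is in general the mass plus divergent terms. We cancel these terms in the interior of $M$, where nothing is known about the metric.

We embed the frame bundle of the reference in a space of tuples of spinors. Wherever a tuple of spinor fields on $M$ is close to the image, projection onto it maps frames of $M$ to frames of the reference. This map transports the required counterterm into $M$. A Hardy inequality pays for cutting the counterterm off elsewhere.

Tuples of spinors are also used in [B1]. Writing the energy as a form on the frame bundle goes back to Sparling; see [DM].

## 2. Identities

Repeated indices are summed.

### Spinors

Let $\mathbb S=\Lambda^*\mathbb C^n$, and let $\Gamma_i$ be the sum of exterior and interior multiplication by the $i$-th basis vector. The $\Gamma_i$ are Hermitian and satisfy $\Gamma_i\Gamma_j+\Gamma_j\Gamma_i=2\delta_{ij}$. Put $\Gamma_{ij}=\frac12[\Gamma_i,\Gamma_j]$. Odd products of the $\Gamma_i$ are traceless, and
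$$2^{-n}\operatorname{tr}(\Gamma_{ij}\Gamma_k\Gamma_l)=\delta_{jk}\delta_{il}-\delta_{ik}\delta_{jl}.\tag{3}$$

For a unit vector $u$ let $\Pi_u=\frac12(1+\Gamma_u)$. The parity operator commutes with $\mathrm{Spin}(n)$ and exchanges the images of $\Pi_u$ and $\Pi_{-u}$. Hence:

$(*)$ An element of $\mathrm{Spin}(n)$, or of its Lie algebra, that acts trivially on the image of $\Pi_u$ is trivial.

Let $\mathbb E=\mathrm{Hom}(\mathbb C^L,\mathbb S)$, with the real inner product $\operatorname{Re}\operatorname{tr}(\Psi^*\Psi')$. By a *spinor* we mean an equivariant $\mathbb E$-valued function on the spin frame bundle. Put
$$\hat\nabla_i=\nabla_i-\tfrac12\Gamma_i,\qquad D=\Gamma_i\nabla_i,\qquad \hat D=\Gamma_i\hat\nabla_i=D-\tfrac n2 .$$
The operator $D$ is formally skew-adjoint. The Lichnerowicz formula reads $-\Gamma_{ij}\nabla_i\nabla_j=R/4$, and it gives
$$(\nabla_i+\tfrac12\Gamma_i)(-\Gamma_{ij}\hat\nabla_j\Psi)=\tfrac14\hat R\,\Psi.\tag{4}$$

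Define the symmetric form $Q(\xi,\xi')=-\langle\xi_i,\Gamma_{ij}\xi'_j\rangle$, so that $Q(\xi):=Q(\xi,\xi)=|\xi|^2-|\Gamma_i\xi_i|^2$. By (4), the vector field $B^i(\Psi)=-\langle\Psi,\Gamma_{ij}\hat\nabla_j\Psi\rangle$ satisfies Witten's identity
$$\operatorname{div}B(\Psi)=Q(\hat\nabla\Psi)+\tfrac14\hat R\,|\Psi|^2.\tag{5}$$

### Maps of frame bundles

Let $(X,b)$ be a spin $n$-manifold with a function $V>0$. On its spin frame bundle $P$ we have the canonical forms $\omega^i$, the connection forms $\theta^{ij}$ and the standard horizontal fields $E_i$. Our conventions are
$$d\omega^i=-\theta^{ik}\wedge\omega^k,\qquad dV_i=V_{ik}\omega^k-\theta^{ik}V_k,\qquad d\Psi=\omega^k\nabla_k\Psi-\tfrac14\theta^{kl}\Gamma_k\Gamma_l\Psi,$$
and $d\theta^{ij}(\cdot,E_j)=\mathrm{Ric}_{ik}\omega^k$. Define
$$\sigma^{ij}=V\theta^{ij}+V_i\omega^j-V_j\omega^i .$$

Let $(M,g)$ be another spin $n$-manifold, with spin frame bundle $P_M$ and standard horizontal fields $Z_i$. Let $p:P_M\to P$ be *any* smooth equivariant map, defined over an open subset of $M$. Put
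$$v_i=dp(Z_i)-E_i,\qquad J^i=-\tfrac12\sigma^{ij}(v_j).$$
A tensor or spinor $T$ on $X$ gives one on $M$, and $\nabla_i(T\circ p)=(\nabla_iT)\circ p+dT(v_i)$. We usually omit "$\circ\,p$".

**Lemma 1.** $\ \operatorname{div}J=\frac14V(\hat R_g-\hat R_b)-\frac12\mathcal S_{ik}\omega^k(v_i)-\frac14d\sigma^{ij}(v_i,v_j)$.

*Proof.* The structure equations give
$$\begin{aligned}d(V\theta^{ij})(\cdot,E_j)&=V\mathrm{Ric}_{ik}\omega^k-V_k\theta^{ik},\\ d(V_i\omega^j)(\cdot,E_j)&=n\,dV_i-V_{ik}\omega^k,\\ d(V_j\omega^i)(\cdot,E_j)&=dV_i-(\Delta V)\omega^i-V_k\theta^{ik}.\end{aligned}$$
Thus $d\sigma^{ij}(\cdot,E_j)=\mathcal S_{ik}\omega^k+(n-1)dV_i$. In particular, $\frac12d\sigma^{ij}(E_i,E_j)=\frac12VR_b+(n-1)\Delta V$.

The bracket $[Z_i,Z_j]$ is vertical, and $p$ preserves fundamental vector fields. Hence $p^*\sigma^{ij}([Z_i,Z_j])=-VR_g$. By antisymmetry in $i,j$,
$$\begin{aligned}Z_i\big(p^*\sigma^{ij}(Z_j)\big)&=\tfrac12d\sigma^{ij}(E_i+v_i,E_j+v_j)-\tfrac12VR_g\\&=\tfrac12V(R_b-R_g)+\mathcal S_{ik}\omega^k(v_i)+\tfrac12d\sigma^{ij}(v_i,v_j)+(n-1)\big(\Delta V+dV_i(v_i)\big).\end{aligned}$$
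Finally, $p^*\sigma^{ij}(Z_j)=-2J^i+(n-1)V_i$ and $Z_i(V_i\circ p)=\Delta V+dV_i(v_i)$. ∎

The frame bundles of two metrics $b$ and $g=b+e$ on the same manifold are *canonically identified* by the endomorphism $(1+e)^{-1/2}$. On an end asymptotic to $b$, call the resulting map $p_\infty:P_M\to P$. Up to errors $O(|e|^2+|e||\nabla e|)$, it satisfies
$$\omega^i(v_k)=-\tfrac12e_{ik},\qquad \theta^{ij}(v_k)=-\tfrac12(\nabla_je_{ik}-\nabla_ie_{jk}).\tag{6}$$
Hence $J=\frac14\mathbb U+O(z^{2\tau-1})$ for $p=p_\infty$. The slices have area $O(z^{1-n})$ and $2\tau>n$, so
$$\liminf_{z\to0}\int_{\{z\}\times\Sigma}g(J,\nu_g)\,dA_g=\tfrac14m(g).\tag{7}$$

### A relative Witten identity

Fix a spinor $\Psi_0:P\to\mathbb E$ on $X$. It need not satisfy any equation. Define on $P$
$$A_i=\hat\nabla_i\Psi_0,\qquad a=\Gamma_iA_i,\qquad \tilde A_i=-\Gamma_{ij}A_j,$$
$$\beta^{ij}=-\langle\Psi_0,\Gamma_{ij}\,d\Psi_0\rangle,\qquad \alpha^{ij}=\beta^{ij}+\tfrac12\sigma^{ij}.$$
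Given $p$ and a spinor $\Psi$ on $M$, put
$$q=\Psi-\Psi_0,\qquad \xi=\hat\nabla\Psi-A,\qquad \zeta_i=d\Psi_0(v_i).$$
Then $\hat\nabla(\Psi_0\circ p)=A+\zeta$ and $\hat\nabla q=\xi-\zeta$. Our counterterm is
$$Y^i:=B^i(\Psi_0\circ p)-J^i+2\langle\tilde A_i,q\rangle=\langle\tilde A_i,\Psi_0+2q\rangle+\alpha^{ij}(v_j).\tag{8}$$

**Lemma 2.** *We have*
$$\operatorname{div}\big(B(\Psi)-Y\big)=Q(\xi)+\tfrac14\hat R_g\big(|\Psi|^2+V-|\Psi_0|^2\big)-\mathcal E,$$
*where*
$$\mathcal E=\tfrac12d\alpha^{ij}(v_i,v_j)+2\langle d\tilde A_i(v_i),q\rangle+\tfrac14\hat R_b\big(V+2\langle\Psi_0,q\rangle\big)+\tfrac12\mathcal S_{ik}\omega^k(v_i).$$

*Proof.* By (4) on $X$,
$$\operatorname{div}\langle\tilde A,q\rangle=Q(A,\xi-\zeta)+\tfrac14\hat R_b\langle\Psi_0,q\rangle+\langle d\tilde A_i(v_i),q\rangle .$$
Apply (5) to $\Psi$ and to $\Psi_0\circ p$, and use Lemma 1. The terms involving $Q$ add up to
$$Q(A+\xi)-Q(A+\zeta)-2Q(A,\xi-\zeta)=Q(\xi)-Q(\zeta).$$
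Differentiating $\beta$ gives $Q(\zeta)=\frac12d\beta^{ij}(v_i,v_j)$. This combines with the $d\sigma$ term of Lemma 1 to give the $d\alpha$ term. ∎

## 3. A pointwise inequality

### Models

Fix a $\mathrm{Spin}(n)$-invariant submanifold $\mathcal P\subset\mathbb E$ of one of two types.

* *End type:* the cone, without its vertex, over a closed submanifold of the unit sphere.
* *Global type:* a properly embedded submanifold contained in $\{|\Psi|\ge1\}$ whose blow-downs converge smoothly, with multiplicity one, to such a cone.

Let $s(\Psi)=\operatorname{dist}(\Psi,\mathcal P)/|\Psi|$. By compactness and scaling, there is $\delta\in(0,\frac1{10}]$ such that the nearest point projection $\pi$ onto $\mathcal P$ is smooth on $\{s<\delta\}$ and satisfies there
$$|d\pi_\Psi-d\pi_{\pi(\Psi)}|\le Cs.\tag{9}$$

An *$\varepsilon$-model with constant $C_0$* is a tuple $(X,b,V,\Psi_0)$ as in §2 in which $\Psi_0$ is a diffeomorphism from $P$ onto an open subset of $\mathcal P$, and which satisfies (M1) and (M2) below. We measure vectors and forms on $P$ using the norm $\|v\|=|d\Psi_0(v)|/|\Psi_0|$, and we write $x=1/V$.

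**(M1)** We have
$$|A|+\|dA\|\le C_0\varepsilon|\Psi_0|,\qquad \|\alpha\|+\|d\alpha\|+\big|V-|\Psi_0|^2\big|\le C_0\varepsilon|\Psi_0|^2 .$$

**(M2)** In the global type, $\Psi_0(P)=\mathcal P$ and $(b,V)$ is static vacuum. In the end type, $\Psi_0(P)=\mathcal P\cap\{|\Psi|^2>1/(2\varepsilon)\}$, $V=|\Psi_0|^2$, and
$$|A|\le C_0x|\Psi_0|,\qquad|\hat R_b|\le C_0x^{n+1/2},\qquad\|\mathcal S_{ik}\omega^k\|\le C_0x^{n-1/2}V.$$

In this section, constants depend only on $\mathcal P$ and $C_0$.

### Cutoff functions

On $\mathbb E\setminus\{0\}$ put $r=(\varepsilon|\Psi|^2)^{-1/2}$ in the end type and $r=0$ in the global type. Let
$$f=r^{2n}(2-r),\qquad t=\delta^{-2}s^2+f,\qquad \mathcal U=\{r<1,\ t<1\}.$$
Let $G=\delta^{-2}s^2+rf$ on $\mathcal U$, and $G=1$ on the rest of $\mathbb E$. Note that $t=1$ on $\partial\mathcal U$. On $\mathcal U$ we have
$$f\le2r,\qquad \tfrac14t^2\le G\le t,\qquad 0\le\tfrac r2f'(r)\le(n-\tfrac r4)f,\qquad |dt|\le C/|\Psi| .\tag{10}$$
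In the end type, $|\pi(\Psi)|^{-2}\le2\varepsilon r^2$ on $\mathcal U$. So in both types $\pi(\mathcal U)\subset\Psi_0(P)$.

Fix a smooth concave nondecreasing function $h(t)$ that equals $t$ for $t\le\frac12$ and is constant for $t\ge\frac34$. Fix a smooth function $\eta(t)\in[0,1]$ that equals $1$ for $t\le\frac14$ and $0$ for $t\ge\frac12$. Both extend by constants from $\mathcal U$ to smooth invariant functions on $\mathbb E$. Define a smooth equivariant map
$$F:\mathbb E\to\mathbb E,\qquad F=\eta\cdot(a\circ\Psi_0^{-1}\circ\pi).$$
By (M1), (9) and (10), $|dF|\le C\varepsilon$.

Now let $\Psi$ be any smooth spinor on any spin $n$-manifold $(M,g)$. Where $\Psi\in\mathcal U$, apply §2 with the map
$$p=\Psi_0^{-1}\circ\pi\circ\Psi .$$
Put $W^i=\langle\Psi,\Gamma_i\Psi\rangle$. For $\kappa>0$ define
$$\mathcal J=B(\Psi)-\eta Y+\kappa hW .$$
This is a smooth vector field on all of $M$.

**Proposition 3.** *There are $\varepsilon_0,\kappa,c,C>0$ such that, for $\varepsilon\le\varepsilon_0$, the map $F$ is $1$-Lipschitz and*
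$$\operatorname{div}\mathcal J\ \ge\ c\big(G|\Psi|^2+1_{\mathcal U}|\xi|^2\big)-C|\hat D\Psi-F(\Psi)|^2-(\hat R_g)_-|\Psi|^2 .$$

*Proof.* Write $\mu=|\Psi|^2$ and $\mathfrak r=\hat D\Psi-F(\Psi)$. Where $\Psi\in\mathcal U$, write $y=|\xi|/|\Psi|$. There $|q|=s|\Psi|$, and $|\Psi_0|$ is comparable to $|\Psi|$. In the end type, $x\le2\varepsilon r^2$.

*Step 1: control of $p$.* Where $\Psi\in\mathcal U$ we have
$$\nabla_i\Psi=d\Psi_0(E_i)+\xi_i+\tfrac12\Gamma_iq,\qquad \zeta_i=d\pi_\Psi(\nabla_i\Psi)-d\Psi_0(E_i).$$
The vector $d\Psi_0(E_i)=A_i+\frac12\Gamma_i\Psi_0$ is tangent to $\mathcal P$ and has length at most $C|\Psi|$. So (9) gives
$$\|v_i\|\le C(y+s).\tag{11}$$

*Step 2: the Witten term.* We claim that
$$\operatorname{div}(B(\Psi)-\eta Y)\ge(\tfrac12-C\varepsilon)1_{\mathcal U}|\xi|^2-C\varepsilon G\mu-2|\mathfrak r|^2-(\hat R_g)_-\mu.\tag{12}$$
Where $\Psi\notin\mathcal U$, this follows from (5). Where $\Psi\in\mathcal U$, write the left side as
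$$\eta\operatorname{div}(B(\Psi)-Y)+(1-\eta)\operatorname{div}B(\Psi)-d\eta(Y)$$
and use Lemma 2 and (5). The total coefficient of $\hat R_g$ is $\frac14\big(\mu+\eta(V-|\Psi_0|^2)\big)$, which lies in $[0,\mu]$.

By (M1) and (11), the first two terms of $\mathcal E$ are bounded by $C\varepsilon\mu(y+s)^2$. The last two vanish in the global type. In the end type they are bounded by
$$C\varepsilon\mu\big(r^{2n+1}+r^{2n-1}(y+s)\big)\le C\varepsilon\mu\big(rf+(y+s)^2\big).$$
Thus $|\mathcal E|\le C\varepsilon(|\xi|^2+G\mu)$.

Where $t\le\frac14$ we have $\eta=1$, $d\eta=0$ and $\Gamma_i\xi_i=\mathfrak r$. Hence $Q(\xi)=|\xi|^2-|\mathfrak r|^2$, and (12) follows.

Where $t>\frac14$ we have $G\ge\frac1{64}$, so $|A|^2\le C\varepsilon G\mu$. Both $Q(\xi)$ and $Q(A+\xi)$ are therefore at least $\frac12|\xi|^2-2|\mathfrak r|^2-C\varepsilon G\mu$. By (8), (M1) and (11), $|Y|\le C\varepsilon\mu(1+y)$. By (10), $|d\eta|\le C(1+y)$. Hence $|d\eta(Y)|\le C\varepsilon(|\xi|^2+G\mu)$. This proves (12).

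*Step 3: the Hardy term.* We claim that, for small $\varepsilon$,
$$\operatorname{div}(hW)\ge\tfrac1{32}G\mu-C1_{\mathcal U}|\xi|^2-C|\mathfrak r|^2.\tag{13}$$
We have $|W|\le\mu$ and $\operatorname{div}W=n\mu+2\langle\Psi,F(\Psi)+\mathfrak r\rangle$. Where $\Psi\notin\mathcal U$, $F$ vanishes and $h\in[\frac12,1]$ is constant, so (13) holds.

Suppose $\Psi\in\mathcal U$. Since $q$ is normal to $\mathcal P$, we have $\langle q,\zeta_i\rangle=0$. Differentiating along $W$ gives
$$\begin{aligned}W(|q|^2)&=\langle q,\Gamma_Wq\rangle+2\langle q,\xi_W\rangle\ge-\mu^2(s^2+2sy),\\ W(\mu)&=|W|^2+2\langle\Psi,\xi_W+A_W\rangle\le\mu^2\big(1+2y+2|A|/|\Psi|\big).\end{aligned}$$
Here $|A|/|\Psi|\le C\varepsilon$, and in the end type $|A|/|\Psi|\le C\varepsilon r^2$. Using $s^2=|q|^2/\mu$, $W(f)=-\frac r2f'\,W(\mu)/\mu$ and (10), we get
$$W(s^2)\ge-\mu\big((2+C\varepsilon)s^2+4sy\big),\qquad W(f)\ge-\mu f\big(n-\tfrac r4+C\varepsilon r+Cy\big).$$
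Since $n-2\ge1$ and $f\le2r$, Young's inequality yields
$$n\mu t+W(t)\ge\mu\big(\tfrac18G-Cy^2\big).$$

Now write
$$\operatorname{div}(hW)=n\mu(h-th')+h'\big(n\mu t+W(t)\big)+2h\langle\Psi,F(\Psi)+\mathfrak r\rangle .$$
We have $h-th'\ge0$, $0\le h'\le1$, $t/2\le h\le t$ and $G\le t$. Therefore, for $t>0$,
$$n(h-th')+\tfrac18h'G\ge\frac{G}{8t}\,h\ge\frac G{16},$$
and both ends vanish at $t=0$. The bounds on $A$ give $h|\langle\Psi,F(\Psi)\rangle|\le C\varepsilon G\mu$. Since $h^2\le4G$, we also have $2h|\langle\Psi,\mathfrak r\rangle|\le\frac1{64}G\mu+C|\mathfrak r|^2$. This proves (13).

Finally, add $\kappa$ times (13) to (12). Choose $\kappa$ small, and then choose $\varepsilon_0$ small compared with $\kappa$. ∎

## 4. The mass inequality

Suppose two Riemannian manifolds are glued along compact isometric boundaries whose mean curvatures have nonnegative sum. We call the interface an *admissible corner*. We use the following known result ([BäH, Theorem 3.7 and §4]; see also [BMN, Theorem 5]).

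**Smoothing theorem.** *If $R>R_0$ on both sides of an admissible corner, where $R_0$ is a constant, then there is a smooth metric with $R>R_0$ that equals the given one outside any prescribed neighbourhood of the corner.*

**Proposition 4.** *Consider an $\varepsilon$-model with $\varepsilon\le\varepsilon_0$. In the end type, assume that $(X,b,V)$ is a neighbourhood of infinity in a reference. In the global type, assume that it is as in Theorem B. Let $(M,g)$ be a complete spin manifold without boundary, with $\hat R_g\ge0$ and an end asymptotic to $b$ on which the two spin structures agree.*

1. *In the end type, $m(g)\ge-8\kappa\,\varepsilon^{-n}\operatorname{vol}(\Sigma,N^{-2}\gamma)$. This also holds if $g$ has an admissible corner.*
2. *In the global type, $m(g)\ge0$. If $m(g)=0$ and $M$ is connected, then $(M,g)$ is isometric to $(X,b)$.*

*Proof.* Let $\Phi$ be a smooth spinor that is supported in the end and equals $\Psi_0\circ p_\infty$ for small $z$. For small $z$ we have $s(\Phi)=0$ and $\eta(\Phi)=1$. So by (6),
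$$\hat D\Phi-F(\Phi)=\Gamma_i\,d\Psi_0(v_i)=O(z^{\tau-1/2}).$$
This lies in $L^2$ because $2\tau>n$.

Since $M$ is complete, $D$ is essentially skew-adjoint on compactly supported spinors [LM, Theorem II.5.7]. Hence $\hat D$ has an inverse on $L^2$ of norm at most $2/n\le2/3$. As $F$ is $1$-Lipschitz, the map
$$\psi\mapsto\hat D^{-1}\big(F(\Phi+\psi)-\hat D\Phi\big)$$
is a contraction of $L^2$. Its fixed point $\psi$ gives a spinor $\Psi=\Phi+\psi$ with
$$\hat D\Psi=F(\Psi),\qquad \|\psi\|_{L^2}\le2\|\hat D\Phi-F(\Phi)\|_{L^2}.\tag{14}$$
Choose smooth compactly supported $\psi_k$ converging to $\psi$ in the graph norm of $D$. Put $\Psi_k=\Phi+\psi_k$. Then $\mathfrak r_k=\hat D\Psi_k-F(\Psi_k)\to0$ in $L^2$.

Apply Proposition 3 to $\Psi_k$. The field $\mathcal J$ vanishes outside the union of the given end and a compact set. For small $z$ we have $q=0$, $p=p_\infty$, $\eta=1$ and $h=f$, so (8) gives
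$$\mathcal J=J+\kappa fW .$$
In the global type $f=0$. In the end type $|fW|\le2\varepsilon^{-n}x^{n-1}$, and the integral of $x^{n-1}$ over $\{z\}\times\Sigma$ tends to $\operatorname{vol}(\Sigma,N^{-2}\gamma)$.

Put $C_1=2\kappa\varepsilon^{-n}\operatorname{vol}(\Sigma,N^{-2}\gamma)$ in the end type and $C_1=0$ in the global type. The divergence theorem and (7) give
$$\tfrac14m(g)+C_1\ge c\int_M\big(G(\Psi_k)|\Psi_k|^2+1_{\mathcal U}(\Psi_k)|\xi_k|^2\big)-C\|\mathfrak r_k\|^2_{L^2}-\int_M(\hat R_g)_-|\Psi_k|^2,\tag{15}$$
where $\xi_k$ denotes the quantity $\xi$ for $\Psi_k$. The last term vanishes. Letting $k\to\infty$ proves both inequalities.

*Corners.* Take $\Phi$ supported away from the corner. Given $\varepsilon'>0$, smooth the corner away from $\operatorname{supp}\Phi$ so that $\hat R\ge-\varepsilon'$. The last integral in (15) is then at most $\varepsilon'\|\psi_k\|_{L^2}^2$. The bound in (14) does not depend on $\varepsilon'$. Let $k\to\infty$ and then $\varepsilon'\to0$.

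*Rigidity.* Suppose $m(g)=0$ in the global type. By elliptic regularity, $\Psi$ is smooth and $\Psi_k\to\Psi$ in $H^1_{\rm loc}$. On $\mathbb E$ we have $G|\Psi|^2\ge\min\{\operatorname{dist}(\Psi,\mathcal P)^2,|\Psi|^2\}$. So (15) and Fatou's lemma show that $\Psi$ takes values in $\mathcal P\cup\{0\}$.

Since $\Phi\notin L^2$, the spinor $\Psi$ is not identically zero. By connectedness it takes values in $\mathcal P$ everywhere. Fatou's lemma now gives $\xi=0$, and (11) gives $v_i=0$. Thus $p$ covers a local isometry $M\to X$. This is a covering because $M$ is complete, and $X$ is simply connected. ∎

## 5. Construction of the models

Identify $P$ with the spin frame bundle of $\bar b=x^2b$, where $x=1/V$. Let $\bar\theta$ and $\bar E_i$ be the connection form and standard horizontal fields of $\bar b$. The conformal change formula for the connection says exactly that
$$\sigma=V\bar\theta .$$
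In particular, $E_i-x\bar E_i$ is the vertical vector with $\bar\theta^{kl}=(V_k\delta_{li}-V_l\delta_{ki})/V$. Also $V_k/V=-\bar E_kx$. Writing $\Psi_0=V^{1/2}\varphi$, we obtain
$$\begin{aligned}V^{-1/2}A_i&=-\tfrac12\Gamma_i\big(1+(\bar E_kx)\Gamma_k\big)\varphi+x\,d\varphi(\bar E_i),\\ V^{-1}\alpha^{ij}&=-\langle\varphi,\Gamma_{ij}\,d\varphi\rangle+\tfrac12\bar\theta^{ij}.\end{aligned}\tag{16}$$

### Proof of Theorem A

The collar has finitely many orientations and spin structures, so we may fix one. The metric $\bar b=N_z^{-2}(dz^2+\gamma_z)$ is $C^3$ on $[0,z_1]\times\Sigma$. Identify its spin frame bundle $\bar P$ canonically with that of $N^{-2}(dz^2+\gamma)$. Thus $\bar P=[0,z_1]\times P_\Sigma$, where $P_\Sigma$ is the restriction of $\bar P$ to $z=0$.

The boundary $z=0$ is totally geodesic. So its unit normal $\nu=-N\partial_z$ is parallel along $\Sigma$, and the image $S^+$ of $\Pi_\nu$ is a parallel subbundle of the $\mathbb S$-bundle over $\Sigma$.

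**Lemma 5.** *For some $L$ there is a smooth equivariant embedding $\varphi:P_\Sigma\to\mathbb E$ such that $\varphi\varphi^*=2^{-n}(1+\Gamma_\nu)$ and $(\bar\nabla\varphi)\varphi^*=0$ along $\Sigma$.*

*Proof.* By the theorem of Narasimhan and Ramanan [NR], every unitary connection on a bundle over a compact manifold is induced by an isometric embedding into a trivial bundle. So there is a bundle map $\jmath:S^+\to\Sigma\times\mathbb C^{L_1}$ with $\jmath^*\jmath=1$ and $\jmath^*\bar\nabla\jmath=0$. Its adjoint $\varphi_1=\jmath^*$ satisfies $\varphi_1\varphi_1^*=\Pi_\nu$ and $(\bar\nabla\varphi_1)\varphi_1^*=0$.

Let $w=(w_1,\dots,w_l)$ embed $\Sigma$ in an open hemisphere of the unit sphere of $\mathbb R^l$. Put
$$\varphi=2^{(1-n)/2}(w_1\varphi_1,\dots,w_l\varphi_1).$$
The two identities follow from $|w|=1$.

The value of $\varphi$ determines $\pm w$, hence the base point, and then the frame by $(*)$. If $d\varphi(v)=0$, then $dw(v)=0$ because $dw\perp w$. So $v$ is vertical, and $v=0$ by $(*)$. ∎

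Note that $|\varphi|=1$. Let $\mathcal P$ be the cone over $\varphi(P_\Sigma)$. Extend $\varphi$ to $\bar P$ independently of $z$, and put $\Psi_0=V^{1/2}\varphi$.

Shrink $z_1$ so that $x$ is increasing in $z$, with $z\partial_z\log x\ge\frac12$. For small $\varepsilon$ let $X=\{0<x<2\varepsilon\}$. Then $\Psi_0$ maps the frame bundle of $X$ diffeomorphically onto $\mathcal P\cap\{|\Psi|^2>1/(2\varepsilon)\}$. The norm
$$\|\cdot\|^2=\tfrac14(d\log x)^2+|d\varphi|^2$$
is uniformly equivalent to $(dz/z)^2$ plus a fixed metric on $P_\Sigma$.

The right sides of (16) are $C^2$ on $\bar P$. The first vanishes at $z=0$, because there $\bar E_kx=-\nu_k$ and $\Gamma_\nu\varphi=\varphi$. The second pulls back to zero on $z=0$. Indeed, on $P_\Sigma$, Lemma 5 and (3) give
$$-\langle\varphi,\Gamma_{ij}d\varphi\rangle=\tfrac14\bar\theta^{kl}\,2^{-n}\operatorname{tr}\big(\Gamma_{ij}\Gamma_k\Gamma_l(1+\Gamma_\nu)\big)=-\tfrac12\bar\theta^{ij}.$$

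Since $\|dz\|=O(z)$, both expressions in (16) and their exterior derivatives are $O(z)$ in the norm $\|\cdot\|$. As $\|d\log V\|\le2$, we conclude that
$$|A|+\|dA\|\le Cx|\Psi_0|,\qquad\|\alpha\|+\|d\alpha\|\le CxV.$$
Also $\|\omega^k\|\le C/x$, so (1) gives the remaining bounds in (M2).

We therefore have an $\varepsilon$-model for every small $\varepsilon$, with $\mathcal P$ and $C_0$ independent of $\varepsilon$. Fix one such $\varepsilon\le\varepsilon_0$. Proposition 4 proves the theorem when $\partial M=\emptyset$.

If $M$ has compact boundary with $H\ge0$, its double is complete and spin and has an admissible corner. So Proposition 4 applies to the double. Finally, orientable $3$-manifolds are spin, and for a nonorientable one we pass to the orientation cover, which doubles the mass. ∎

**Remark 6 (uniformity).** Let $(b^\lambda,V^\lambda)$ be references with common $z_1$ and $K$. Suppose that, as $\lambda\to\infty$, $(\gamma_z^\lambda,N_z^\lambda)$ converges in $C^3([0,z_1]\times\Sigma)$ to the data of a reference. Then one constant in Theorem A works for all large $\lambda$, with admissible corners allowed.

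To see this, use the bundle $[0,z_1]\times P_\Sigma$ and the map $\varphi$ of the limit. The canonical identifications preserve the unit normal, so the first expression in (16) still vanishes at $z=0$, with uniform $C^2$ bounds. The second changes by $o(1)$ in $C^2$. Hence there is $C_0$ such that, for each fixed small $\varepsilon$, conditions (M1) and (M2) hold for all large $\lambda$.

### Proof of Theorem B

Take $\mathbb E=\mathrm{End}(\mathbb S)$. On $\mathbb H^n$ the connection $\hat\nabla$ is flat. Let $\Psi_0$ be the $\hat\nabla$-parallel spinor that equals $2^{-n/2}\,\mathrm{Id}$ at a frame over the origin. Transport this frame a distance $\rho$ in the unit direction $u$ and rotate it by $o^{-1}\in\mathrm{Spin}(n)$. At the resulting frame,
$$\Psi_0=2^{-n/2}\,o\exp(\tfrac\rho2\Gamma_u)=2^{-n/2}e^{\rho/2}\,o\,(\Pi_u+e^{-\rho}\Pi_{-u}).\tag{17}$$
Thus $|\Psi_0|^2=V_0$, and $\Psi_0$ is a proper embedding by polar decomposition.

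By $(*)$, the map $(o,u)\mapsto o\,\Pi_u$ is also an embedding. So (17) shows that the image $\mathcal P$ of $\Psi_0$ is of global type. Moreover, $(o,u,e^{-\rho})$ smoothly parametrizes the frame bundle $\bar P$ of the closed hemisphere near its boundary. Hence $V_0^{-1/2}\Psi_0$ is smooth on $\bar P$, and $\|\cdot\|$ dominates a smooth metric on $\bar P$.

For $(b_0,V_0)$ we have $A=0$, and
$$d\Psi_0=\big(\tfrac12\omega^k\Gamma_k-\tfrac14\theta^{kl}\Gamma_k\Gamma_l\big)\Psi_0,\qquad\Psi_0\Psi_0^*=2^{-n}\big(V_0+(V_0)_l\Gamma_l\big).$$
By (3) these give $\beta=-\frac12\sigma$, that is, $\alpha=0$.

For a nearby pair $(b,V)$, identify the frame bundles canonically and keep the same $\Psi_0$. The right sides of (16) depend continuously, in $C^1(\bar P)$, on $(V_0^{-2}b,V/V_0)\in C^2$. They vanish for $(b_0,V_0)$. Also $\|d\log V\|$ is uniformly bounded. So if $\epsilon_n$ is small enough, (M1) holds with $C_0=1$ and $\varepsilon=\varepsilon_0$. Condition (M2) holds by hypothesis. Apply Proposition 4(2). ∎

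## 6. Proof of Theorem C

### Step 1: a reference adapted to the boundary

Put $\ell=1/\lambda$ and $\mathfrak d^0=(\gamma,1)$. With $T_z$ as in (2), define
$$\mathfrak d^{k+1}=\mathfrak d^0-\big(T_\ell(\mathfrak d^k)-\mathfrak d^k\big).$$
The operator $T_\ell-\mathrm{id}$ is a finite sum of fixed differential operators with coefficients $O(\ell^2)$. By induction,
$$T_\ell(\mathfrak d^k)-\mathfrak d^0=\mathfrak d^k-\mathfrak d^{k+1}=O(\ell^{2k+2})$$
with all derivatives. Choose $\phi\in C_c^\infty((\frac12,2))$ with $\phi(1)=1$, and set
$$(\gamma_z^\lambda,N_z^\lambda)=T_z(\mathfrak d^n)+\phi(z/\ell)\big(\mathfrak d^0-T_\ell(\mathfrak d^n)\big).$$

The last term is $O(z^{2n+2})$, together with its derivatives in $z\partial_z$ and along $\Sigma$. So these data define references $(b,V)=(b^\lambda,V^\lambda)$ to which Remark 6 applies. On the slice $z=\ell$, the induced metric is exactly $\lambda^2\gamma$ and $V=\lambda$.

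The slices have mean curvature $H_b=n-1-\frac z2\operatorname{tr}\big((\gamma^\lambda_z)^{-1}\partial_z\gamma^\lambda_z\big)$. Taylor expansion of the iteration gives
$$H_b|_{z=\ell}=n-1+\sum_{2\le2j<n}a_j\lambda^{-2j}+a'\lambda^{-n}\log\lambda+O(\lambda^{-n}),$$
where $a_j$ and $a'$ are local invariants of $\gamma$. The $z^2$ coefficient of the Fefferman–Graham expansion is minus the Schouten tensor of $dt^2+\gamma$. Taking its trace over $\Sigma$ gives $a_1=R_\gamma/(2(n-2))$.

It remains to prove
$$\Lambda_\lambda=\lambda\int_\Sigma H_b|_{z=\ell}\,d\mathrm{vol}_\gamma+O(\lambda^{1-n}).\tag{18}$$

### Step 2: quasi-spherical extensions

We follow Bartnik [Ba], Shi–Tam [ST] and Lu–Miao [LuM]. Constants $C$ are independent of $\lambda$, and we work in a fixed small collar.

Put $\rho=-\log z$ and write $b=d\rho^2+g_\rho$. Let $R_\rho$, $\Delta_\rho$ and $\mathrm{II}$ be the scalar curvature, Laplacian and second fundamental form of the slices. Let $k=(K+1)z^{n+1/2}$. By [SWW, Lemma 2.1], the metric $\tilde g=u^2d\rho^2+g_\rho$ has scalar curvature $R_b+k>-n(n-1)$ exactly when
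$$2H_b\,\partial_\rho u=2u^2\Delta_\rho u+(R_\rho-R_b)(u-u^3)+ku^3.\tag{19}$$
Here $H_b=n-1+O(z^2)$ and $R_\rho-R_b=n(n-1)+O(z^2)$.

Start (19) at a slice $z=z_*$ with any smooth $u_*>0$. The function $w=u^{-2}$ satisfies
$$H_b\,\partial_\rho w=-2u^{-1}\Delta_\rho u-(R_\rho-R_b)(w-1)-k.$$
By the maximum principle, $w\ge\min\{\frac12,\min u_*^{-2}\}$. Likewise $d(\rho)=\max|w-1|$ satisfies $d'\le-(n-Cz^2)d+Cz^{n+1/2}$ almost everywhere. Hence
$$|u^{-2}-1|\le Cz^n\big(1+z_*^{-n}\max|u_*^{-2}-1|\big).\tag{20}$$

So (19) stays uniformly parabolic and the solution exists for all $\rho$. Interior parabolic estimates on cylinders of unit $b$-size give $|du|_b=O(z^n)$. Thus $\tilde g$ is asymptotic to $b$.

Define
$$\mathfrak m(\rho)=\int VH_b(1-u^{-1})\,dA_{g_\rho}.$$
For $e=(u^2-1)d\rho^2$ we have $\mathbb U(\nu)=VH_b(u^2-1)$. By (20), $m(\tilde g)=2\liminf_{\rho\to\infty}\mathfrak m(\rho)$.

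To differentiate $\mathfrak m$, put
$$\Theta=H_b\,\partial_\rho V+\tfrac12V\big(H_b^2-|\mathrm{II}|^2\big)=\big(\tfrac12n(n-1)+O(z^2)\big)V.$$
The variation formula for mean curvature and the Gauss equation give
$$\partial_\rho(H_b/u)=-\Delta_\rho u+\tfrac u2(R_\rho-R_b-k)-\tfrac1{2u}\big(H_b^2+|\mathrm{II}|^2\big),$$
$$-\Delta_\rho V+\tfrac12V(R_\rho-R_b)=\Theta-\mathcal S(\nu,\nu).$$
The first formula also holds with $u=1$ and $k=0$. Integrating by parts, we obtain
$$\mathfrak m'=\int\Big(-\Theta\,\frac{(u-1)^2}{u}+(u-1)\,\mathcal S(\nu,\nu)+\tfrac12ukV\Big)dA_{g_\rho}.$$

By (1), the last two terms are bounded by $Cz^{n+1/2}V(1+u)$. Since $1+u\le C\big(1+(u-1)^2/u\big)$, the first term absorbs their dependence on $u$. Hence $\mathfrak m'\le Ce^{-\rho/2}$, and so
$$m(\tilde g)\le2\,\mathfrak m|_{z=z_*}+C,\tag{21}$$
with $C$ independent of $z_*$ and $u_*$.

### Step 3: the upper bound

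Take a fill-in as in the definition of $\Lambda_\lambda$ and multiply its metric by $\lambda^2$. Attach $\tilde g$ at $z_*=\ell$, with $u_*=\lambda H_b/H$. The mean curvatures match, so the corner is admissible. The resulting manifold is complete and spin, and has $\hat R\ge0$.

By Remark 6, $m(\tilde g)\ge-C$. Then (21) gives
$$\lambda^n\int_\Sigma\big(H_b|_{z=\ell}-H/\lambda\big)\,d\mathrm{vol}_\gamma=\mathfrak m|_{z=\ell}\ge-C .$$
This is the upper bound in (18).

### Step 4: the lower bound

Fix a compact spin manifold $\Omega$ with boundary $(\Sigma,\gamma)$ and $H>0$, with no condition on its scalar curvature. Fix a small $z_*$. For large $\lambda$, the metric $\gamma^\lambda_{z_*}$ is $C^2$-close to $\gamma$. So a $C^2$-small change of the metric of $\Omega$ induces $\gamma^\lambda_{z_*}$ on the boundary.

Multiply this metric by $z_*^{-2}$. If $z_*$ was chosen small enough, then $\hat R>0$. The boundary mean curvature lies between two positive constants independent of $\lambda$.

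Attach $\tilde g$ on $\{\ell\le z\le z_*\}$ with matching mean curvature, and smooth the corner keeping $\hat R>0$. By (20), $|u-1|\le C\lambda^{-n}$ at $z=\ell$. Multiplying the metric by $\lambda^{-2}$ gives a spin fill-in of $(\Sigma,\gamma)$ with $R>-n(n-1)\lambda^2$ and
$$H=\lambda H_b/u=\lambda H_b+O(\lambda^{1-n})>0.$$
This proves (18), and with it Theorem C. ∎
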